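\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbD}{\mathbb D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\av}{\operatorname{av}}
\newcommand{\dist}{\operatorname{dist}}

\title{The Hard Wall Probability of the 2D Harmonic Crystal in a Polygon:\\
Corner Exponents and Central Charge 25}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the probability that the discrete Gaussian free field on a planar
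lattice polygon, with Dirichlet boundary conditions, is non-negative
everywhere. This probability was known to decay exponentially in the
perimeter. We determine it up to a factor $1+o(1)$ and one slowly varying
function of the size. The surface term is followed by a power of the size,
whose exponent is an explicit function of the angles, and by the regularized
determinant of the Laplacian to the power $-12$. For the $N\times N$ square
the probability is $e^{-4\kappa N}N^{6+o(1)}$. We also find the Casimir term
in a strip. Thus the field above a hard wall has the finite size corrections
of a conformal field theory with central charge $25$. The proof rests on a
screening estimate, by which the conditioned field forgets its boundary values.
\end{abstract}

\section{Introduction}
\subsection{Setup and Results}

For finite $D\subset\bbZ^2$ let $h^D$ be the discrete Gaussian free field
(DGFF) on $D$. It vanishes off $D$ and has density proportional to
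$e^{-\frac12\langle h,Lh\rangle}$, where
$Lh(x):=\frac14\sum_{y\sim x}(h(x)-h(y))$. A subset of $\bbR^2$ used in place
of $D$ stands for its set of lattice points. Our subject is the hard wall event
in the full domain,
\[
\Omega^+_D:=\{h^D(x)\ge0\text{ for all }x\in D\}.
\]

A \emph{polygon} is the interior of a simple closed polygonal curve whose
sides have rational directions. It is a \emph{lattice polygon} if its vertices
lie in $\bbZ^2$. The \emph{type} of a polygon $P$ is the list
$(e_1,\dots,e_k)$ of the primitive integer vectors pointing along its sides,
in counterclockwise order. We write $a_i(P)$ for the side lengths. The type
determines the interior angles $\theta_i\in(0,2\pi)$, and hence
\[
\Theta:=\sum_i\Big(\frac{\pi}{\theta_i}-\frac{\theta_i}{\pi}\Big).
\]
Let $\det\Delta_W:=e^{-\zeta_W'(0)}$ be the zeta-regularized determinant of
the Dirichlet Laplacian of a planar domain $W$. A positive sequence $\cL$ is
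\emph{slowly varying} if $\cL(\lfloor\lambda N\rfloor)/\cL(N)\to1$ for all
$\lambda>0$. Such a sequence is $N^{o(1)}$.

\begin{theorem}\label{t:main}
There are constants $\kappa(e)\in(0,\infty)$, invariant under the rotations of
$\bbZ^2$, and for each type a slowly varying sequence $\cL$, with the following
property. Let $P$ be a polygon and let $P_N$ be lattice polygons of the same
type, such that the vertices of $N^{-1}P_N$ converge to the corresponding
vertices of $P$. Then
\begin{equation}\label{e:main}
\bbP(\Omega^+_{P_N})=(1+o(1))\;e^{-\sum_i\kappa(e_i)a_i(P_N)}\;
N^{\Theta}\,\cL(N)\;(\det\Delta_P)^{-12}.
\end{equation}
\end{theorem}

Let $\Pi_{a,n}:=(0,a)\times(0,n)$ and $\kappa:=\kappa((1,0))$. For rectangles
$\Theta=6$, and $\det\Delta_{\Pi_{a,n}}=\eta(in/a)/\sqrt{2a}$ by \cite{DD},
where $\eta(i\lambda)=e^{-\pi\lambda/12}\prod_{j\ge1}(1-e^{-2\pi j\lambda})$
is the Dedekind function. This gives:

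\begin{corollary}\label{c:rect}
There is a slowly varying $\cL_\square$ such that, as $a\to\infty$ with
$n/a\to\lambda\in(0,\infty)$,
\[
\bbP(\Omega^+_{\Pi_{a,n}})=(1+o(1))\,e^{-2\kappa(a+n)}\,a^6\,\cL_\square(a)\,
\eta(i\lambda)^{-12}.
\]
In particular $\bbP(\Omega^+_{\Pi_{N,N}})=e^{-4\kappa N}N^{6+o(1)}$.
\end{corollary}

In a strip the slowly varying factor plays no role.

\begin{theorem}\label{t:strip}
The following limit exists for each $a\ge2$, and as $a\to\infty$,
\[
\lim_{n\to\infty}\frac1n\log\bbP(\Omega^+_{\Pi_{a,n}})
=-2\kappa+\frac{\pi+o(1)}{a}.
\]
\end{theorem}

\subsection{Top-level proof}

Put $g:=2/\pi$, $\gamma:=2\sqrt g$, $\alpha:=4/\gamma$ and
\[
m(r):=\gamma\big(\log r-\tfrac38\log\log(r\vee \mathrm e)\big),\qquad r\ge1.
\]
Then $m(1)=0$, and $\frac58\gamma\le dm/d\log r\le\gamma$. The minimum of the
DGFF in a domain of size $N$ is $-m(N)+O(1)$ \cite{BZ}. For
$\psi:D\to(-\infty,\infty]$ let
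\[
F_D(\psi):=\log\bbP(h^D+\psi\ge0\text{ on }D).
\]
We want $F_D(0)$. We reach it from $F_D(m(N)-O(1))$, which has a scaling
limit, by moving through the constants $\psi=m(\ell)$, $1\le\ell\le N$.

The scaling limit is due to Biskup and Louidor
\cite[Theorems 2.1 and 2.5]{BL20}. For each Jordan domain $W$ there is an
a.s.\ finite random measure $Z^W$ such that the extreme local maxima of the
DGFF on lattice approximations of $NW$, with positions divided by $N$ and
heights centered by $m(N)$, converge to a Poisson process of intensity
$Z^W(dx)\otimes e^{-\alpha y}dy$. If $f$ is a conformal map between Jordan
domains, then $Z^{f(W)}\circ f$ has the law of $|f'|^4Z^W$. For bounded
continuous $\sigma$ set
\[
\cF(W,\sigma):=\log\bbE\exp\Big(-\alpha^{-1}\int e^{4\sigma}\,dZ^W\Big).
\]
This is the limit of $F_{NW}(m(N)-\gamma\sigma(\cdot/N))$, see
Lemma~\ref{l:conv}. For $s\in\bbR$ and $\log|f'|$ bounded,
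\begin{equation}\label{e:cov}
\cF(f(W),s)=\cF(W,s+\log|f'|).
\end{equation}

To use \eqref{e:cov} we round the corners. Fix a type. In suitable coordinates
the sector at the $i$-th vertex is the region above the graph of a multiple of
$|x|$. Fix a smoothing of this function which alters the sector only inside
the unit disc. For small $\epsilon>0$, let $P^\epsilon$ be obtained from $P$
by inserting these smoothings, scaled by $\epsilon$, at all vertices. Let
$P_N^\epsilon$ be obtained from $P_N$ in the same way with the scale
$\epsilon N$. For $\epsilon=0$ nothing is changed.

The first ingredient says that lowering the boundary condition affects two
polygons of the same type in the same way, apart from terms linear in the side
lengths.

\begin{theorem}\label{t:compare}
There are numbers $\kappa_\ell(e)\in[0,\infty)$, $\ell\ge1$, invariant under
the rotations of $\bbZ^2$, such that $\kappa(e):=\kappa_1(e)>0$, the limit
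$\kappa_*(e):=\lim_{\ell\to\infty}\ell\kappa_\ell(e)$ exists and is finite,
and the following holds. Let $(P_N,P)$ and $(\tilde P_N,\tilde P)$ be as in
Theorem~\ref{t:main}, of the same type, and set
\[
X_N^\epsilon(\ell):=F_{P_N^\epsilon}(m(\ell))-F_{\tilde P_N^\epsilon}(m(\ell))
+\sum_i\kappa_\ell(e_i)\big(a_i(P_N)-a_i(\tilde P_N)\big).
\]
There are $C,\epsilon_0>0$ such that for $0\le\epsilon\le\epsilon_0$, all
large $N$ and $1\le\ell'\le\ell\le N$,
\begin{equation}\label{e:compare}
|X_N^\epsilon(\ell')-X_N^\epsilon(\ell)|\le\frac{C}{1+\log(N/\ell)}.
\end{equation}
\end{theorem}

The second ingredient concerns the continuum.

\begin{theorem}\label{t:smooth}
Fix $\chi\in C_c^\infty(\bbR)$ with $\int\chi=1$. There are $c_1,c_2\in\bbR$
such that for every smooth Jordan domain $W$, as $s\to\infty$,
\[
\int\chi(t-s)\,\cF(W,t)\,dt=-c_1|\partial W|\,e^s+4s-12\log\det\Delta_W+c_2+o(1).
\]
\end{theorem}

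\begin{proof}[Proof of Theorem~\ref{t:main}]
Take two sequences as in Theorem~\ref{t:compare}. Since
$m(Ne^{-s})=m(N)-\gamma s+o(1)$, Lemma~\ref{l:conv} shows that
$X_N^\epsilon(Ne^{-s})$ converges to
\[
X^\epsilon(s):=\cF(P^\epsilon,s)-\cF(\tilde P^\epsilon,s)
+e^s\sum_i\kappa_*(e_i)\big(a_i(P)-a_i(\tilde P)\big).
\]
By \eqref{e:compare}, $X^\epsilon(s)$ has a finite limit $X^\epsilon(\infty)$,
and $|X^\epsilon(s)-X^\epsilon(\infty)|\le C/s$ uniformly in $\epsilon$. Let
\[
Y^\epsilon:=-12\log(\det\Delta_{P^\epsilon}/\det\Delta_{\tilde P^\epsilon}).
\]
For $\epsilon>0$, Theorem~\ref{t:smooth} gives
$\int\chi(t-s)X^\epsilon(t)dt=c'e^s+Y^\epsilon+o(1)$ for some real $c'$. The
left side converges, so $c'=0$ and $X^\epsilon(\infty)=Y^\epsilon$. Letting
$\epsilon\to0$ with the help of Lemma~\ref{l:round}, we get
$|X^0(s)-Y^0|\le C/s$. Now \eqref{e:compare} with $\ell'=1$ and $\ell=Ne^{-s}$
yields $\limsup_N|X_N^0(1)-Y^0|\le2C/s$ for all $s>0$. That is,
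\begin{equation}\label{e:ratio}
\frac{e^{\sum_i\kappa(e_i)a_i(P_N)}\,\bbP(\Omega^+_{P_N})}
{e^{\sum_i\kappa(e_i)a_i(\tilde P_N)}\,\bbP(\Omega^+_{\tilde P_N})}
\longrightarrow\Big(\frac{\det\Delta_P}{\det\Delta_{\tilde P}}\Big)^{-12}.
\end{equation}

Fix one lattice polygon $\tilde P$ of the given type, and define $\cL(N)$ by
requiring \eqref{e:main} to hold without error for $N\tilde P$. Then
\eqref{e:ratio} gives \eqref{e:main} in general. The constant term in the heat
trace of a polygon is $\zeta_{\tilde P}(0)=\Theta/24$ \cite{vdBS}, so
$\det\Delta_{\lambda\tilde P}=\lambda^{-\Theta/12}\det\Delta_{\tilde P}$.
Applying \eqref{e:main} to $P_N=\lfloor\lambda N\rfloor\tilde P$ therefore
shows that $\cL$ is slowly varying.
\end{proof}

\subsection{Discussion}

For a wall at macroscopic distance from the boundary, the logarithm of the hard
wall probability was found to leading order by Bolthausen, Deuschel and
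Giacomin \cite{BDG}. Fels, Louidor and Wu \cite{FLW}, whose paper is the
starting point of this one, obtained the order of the next term. Their
argument passes through the right tail of the minimum in a full domain, which
Ding \cite{Ding} had shown to be doubly exponential. Fels, Louidor and Ma
\cite{FLM} then identified the second term, and the mean height up to
$O(\log^*N)$. For the binary tree see \cite{FHL}.

When the wall covers the full domain, the logarithm of the probability is of
the order of the perimeter. This is due to Deuschel and Giacomin \cite{DG},
after Deuschel \cite{Deu} in dimensions $d\ge3$. The most recent result is
\cite[Theorem 1.5]{FLM}, which in our notation gives
$-F_{NW}(m(\ell))\asymp N/\ell$ for $1\le\ell\le N$ and $C^{1,1}$ domains $W$.
The picture of a boundary layer of width $\ell$ is explained there. To our
knowledge no term beyond the surface order was known.

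Conformal field theory predicts the finite size corrections to the logarithm of
a critical partition function in terms of the central charge $\mathsf c$. They
are $\pi\mathsf c/(24a)$ per unit length of a strip \cite{Aff,BCN},
$(\mathsf c\,\Theta/24)\log N$ for a polygon \cite{CP}, and
$-(\mathsf c/2)\log\eta$ for the shape of a rectangle \cite{KV}. The DGFF has
$\mathsf c=1$. The partition function with a wall is that of the DGFF times
$\bbP(\Omega_D^+)$, and in all three formulas our results add $24$. The value
$25$ is the central charge $1+6Q^2$ of Liouville theory at the critical point
$Q=2$. This suggests that the conditioned field is a lattice version of the
Liouville theory on the pseudosphere of \cite{ZZ}. That picture guided the
proof, but is not used in it.

The difficulty is that \eqref{e:cov} holds only in the limit, while the terms
we seek lie below a lattice-dependent term of order $N$. The two are separated
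by Proposition~\ref{p:screen}. Without a wall, raising the boundary condition
raises the whole field by the same amount. With a wall, the response at
distance $d$ from a boundary at height $m(\ell)$ decays in $\log(d/\ell)$,
fast enough to be integrated over all boundary heights. Both
Theorem~\ref{t:compare} and Theorem~\ref{t:smooth} follow from this. One of the
steps, the lower bound in Lemma~\ref{l:mean}, also applies to a wall in the
bulk and removes the $\log^*N$ from \cite[Theorem 1.1]{FLM}.

We do not identify $\cL$. Replacing $\gamma$ by $dm/d\log r$ at each scale $r$
suggests that $\cL(N)$ is asymptotic to a multiple of
$(\log N)^{-3\Theta/4}$. This is only a conjecture. A proof along our lines
would need a quantitative lattice form of \eqref{e:cov}.

\subsection*{Organization of the paper}
Section~\ref{s:pre} contains notation and auxiliary lemmas. The screening
estimate is proved in Section~\ref{s:screen}. Theorems~\ref{t:compare}
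and~\ref{t:strip} are proved in Section~\ref{s:compare}, and
Theorem~\ref{t:smooth} in Section~\ref{s:smooth}. Section~\ref{s:aux} proves
the auxiliary lemmas.

\section{Preliminaries}\label{s:pre}
\subsection{Notation}

Let $Q_r(x):=\{y\in\bbZ^2:|y-x|_\infty<r\}$ and $Q_r:=Q_r(0)$. For
$D\subset\bbZ^2$, $\partial D$ is the outer vertex boundary and
$d(x):=\dist_\infty(x,\bbZ^2\setminus D)$. We write $L_D$ for $L$ with zero
boundary values, $G_D:=L_D^{-1}$, $\log_+:=\log\vee\,0$, and
$\rho(S):=\sum_{x\in S}\rho(x)$. For $b:\partial D\to\bbR$ put
\[
Bb(x):=\tfrac14\sum_{z\in\partial D,\,z\sim x}b(z),\qquad x\in D,
\]
so that $\hat b:=G_DBb$ is the harmonic extension of $b$.

Let $u_\psi$ and $\Gamma_\psi$ be the mean and the covariance matrix of $h^D$
conditioned on $h^D+\psi\ge0$. Let $\mu_{D,b}$ be the law of $h=h^D+\hat b$
conditioned on $h\ge0$ in $D$, and $\bbE_{D,b}$ its expectation. Its mean is
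$\hat b+u_{\hat b}$. It has the Gibbs property: given $h$ off $U\subset D$,
the law in $U$ is $\mu_{U,h|_{\partial U}}$.

We call $D$ \emph{regular}, with constant $A$, if
\begin{itemize}
\item[(R1)] each point of $\bbZ^2\setminus D$ is within distance $A$ of an
infinite connected subset of $\bbZ^2\setminus D$;
\item[(R2)] $|\{x\in D\cap Q_R(y):d(x)\le r\}|\le ArR$ for all $y$ and
$1\le r\le R$.
\end{itemize}
Rectangles, discs, and intersections of half-planes with boxes are regular with
an absolute constant. The sets $P_N^\epsilon$ have uniformly Lipschitz
boundaries, so they are regular uniformly in small $\epsilon$ and large $N$.
Constants $c,C\in(0,\infty)$ may depend on $A$ and change from line to line.

By (R1) and the Beurling estimate \cite[Section 6.8]{LL}, if
$r\ge d(y)\vee1$, then a simple random walk from $Q_{2r}(y)$ leaves
$Q_{Mr}(y)$ before it leaves $D\cup Q_{2r}(y)$ with probability at most
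$CM^{-1/2}$. Expressing the Green function by the potential kernel then gives
\begin{equation}\label{e:green}
G_{D\cup Q_{2r}(y)}(x,x')\le g\log\frac{r}{1+|x-x'|}+C,\qquad x,x'\in Q_{2r}(y).
\end{equation}

\subsection{Auxiliary lemmas}

We use three known bounds on the maximum, from \cite{BZ} and
\cite[Lemma 3.8]{BDZ}. For $r\ge1$, $K\ge0$ and $S\subset Q_r$,
\begin{gather}
\bbP\big(\max h^{Q_r}\ge m(r)-C\big)\ge\tfrac12,\qquad
\bbP\big(\max h^{Q_r}\ge m(r)+K\big)\le Ce^{-cK},\label{e:max}\\
\bbP\big(\max_Sh^{Q_r}\ge m(r)-K\big)\le Ce^{CK}(|S|/r^2)^{1/2}.\label{e:small}
\end{gather}
The next four lemmas are proved in Section~\ref{s:aux}. The convexity in
Lemma~\ref{l:basic}(b) is a one-sided relative of the GHS inequality
\cite{EMN}. The rest of that lemma is standard.

\begin{lemma}\label{l:basic}
Let $D$ be finite.
\begin{itemize}
\item[(a)] $F_D$ is concave and non-decreasing. Its gradient is
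$\rho_\psi:=L_Du_\psi\ge0$ and its Hessian is $L_D(\Gamma_\psi-G_D)L_D$.
\item[(b)] $u_\psi(x)$ is non-increasing in $\psi$, and convex in
$\psi\in\bbR^D$.
\item[(c)] $\mu_{D,b}$ satisfies the FKG inequality and is stochastically
increasing in $b$. If the wall is placed only on a subset of $D$, the law is
increasing in $b$ and in the subset. One can couple $h\sim\mu_{D,b}$ and
$h'\sim\mu_{D,b+1}$ so that $h\le h'\le h+1$. Also, $\rho_{\hat b}(x)$ is
non-increasing in $b$.
\item[(d)] If $h$ is a deterministic shift of $h^D$ conditioned to lie in a
convex set, then $\bbE\Psi(h-\bbE h)\le\bbE\Psi(h^D)$ for all convex $\Psi$.
\end{itemize}
\end{lemma}

The derivative of $\bbE_{D,b}h$ with respect to $b$ in a direction $f\ge0$ is
$v=\Gamma_{\hat b}Bf$. Since $L_D\bbE_{D,b}h=Bb+\rho_{\hat b}$, parts (b) and
(c) give
\begin{equation}\label{e:resp}
0\le v\le\max f,\qquad L_Dv\le Bf.
\end{equation}
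The response to a uniform lift of the boundary is denoted by
$q_{D,b}:=\Gamma_{\hat b}B1$, and we set $q_{D,b}:=0$ off $D$.

\begin{lemma}\label{l:free}
In (a) and (b), let $D$ be finite and regular, $1\le s\le r$ and $d(y)\le r$.
\begin{itemize}
\item[(a)] The harmonic extension $\varphi$ of $h^{D\cup Q_{2s}(y)}$ from
$\partial Q_{2s}(y)$ satisfies
$\bbE\exp\big(c\max_{Q_s(y)}\varphi^2/\log(2r/s)\big)\le2$.
\item[(b)] For $K\ge0$,
$\bbE\big(\max_{D\cap Q_s(y)}h^D-m(r)-K\big)_+\le Ce^{-cK}(s/r)^c$.
\item[(c)] Let $\delta>0$, $K\ge0$, and let $s\ge s_0(\delta)$ be an integer.
If $\psi:Q_{2s}\to\bbR$ is at most $m(s)+K$ on $Q_s$, then in the domain
$Q_{2s}$ we have $u_\psi\ge c_\delta e^{-\delta K^2}$ on $Q_s\cup\partial Q_s$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{l:conv}
Let $W$ be a Lipschitz Jordan domain. Suppose that for each $\delta>0$ and all
large $N$, the set $D_N\subset\bbZ^2$ differs from $NW\cap\bbZ^2$ only within
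distance $\delta N$ of $N\partial W$. Let $\sigma\in C(\bbR^2)$ and
$\max_{D_N}|\sigma_N-\sigma(\cdot/N)|\to0$. Then
$F_{D_N}(m(N)-\gamma\sigma_N)\to\cF(W,\sigma)$.
\end{lemma}

\begin{lemma}\label{l:round}
Let $P,\tilde P$ be polygons of the same type and $s\in\bbR$. As
$\epsilon\to0$, we have $\cF(P^\epsilon,s)\to\cF(P,s)$ and
$\det\Delta_{P^\epsilon}/\det\Delta_{\tilde P^\epsilon}\to
\det\Delta_P/\det\Delta_{\tilde P}$.
\end{lemma}

\section{The screening estimate}\label{s:screen}

\begin{proposition}\label{p:screen}
Let $D$ be finite and regular, $\ell\ge1$ and $0\le b\le m(\ell)$. Then
\begin{equation}\label{e:screen}
q_{D,b}(x)\le C\big(1+\log_+(d(x)/\ell)\big)^{-4},\qquad x\in D.
\end{equation}
Consequently, for all $y$ and $R\ge1$,
\begin{equation}\label{e:screensum}
\sum_{x\in Q_R(y)}q_{D,b}(x)\le CR^2\big(1+\log_+(R/\ell)\big)^{-4}.
\end{equation}
\end{proposition}

We will show that at each scale above $\ell$ the wall exerts a force, which
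weakens when the field is raised. Part of any lift is thereby absorbed. This
needs two lemmas, proved in the subsections below.

\begin{lemma}\label{l:mean}
In the setting of Proposition~\ref{p:screen},
\[
m(d(x))-C\le\bbE_{D,b}h(x)\le m(\ell+d(x))+C,\qquad x\in D.
\]
The lower bound holds for all finite $D$ and all $b\ge0$.
\end{lemma}

\begin{lemma}\label{l:cost}
Let $b\ge0$, $s\in\mathbb N$, $Q_{8s}(x)\subset D$ and $Q:=Q_{2s}(x)$. If
$\psi$ is the harmonic extension of $h|_{\partial Q}$ to $Q$, then
$\bbE_{D,b}\,e^{-F_Q(\psi)}\le C$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p:screen}]
Couple $h\le h'\le h+1$ as in Lemma~\ref{l:basic}(c), and let $v:=\bbE(h'-h)$.
Then $0\le v\le1$ and $v$ is subharmonic in $D$. By convexity, $q_{D,b}\le v$.
Let $v_k$ be the maximum of $v$ over $\{d\ge2^k\ell\}$, or $0$ if this set is
empty. We claim that for $k$ larger than a constant,
\begin{equation}\label{e:rec}
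v_{k+1}+c\,v_{k+1}^{5/4}\le v_k.
\end{equation}
This gives $v_{k+1}^{-1/4}\ge v_k^{-1/4}+c$ and hence \eqref{e:screen}. For
$R\ge\ell$, \eqref{e:screensum} follows by using (R2) on
$\{d\le\sqrt{R\ell}\}$ and \eqref{e:screen} elsewhere. For $R<\ell$ it is
trivial.

Fix $x$ with $d(x)\ge2^{k+1}\ell$ and $v(x)>0$. Put $s:=\lfloor d(x)/8\rfloor$
and $Q:=Q_{2s}(x)$. Let $\psi\le\psi'$ be the harmonic extensions of $h,h'$
from $\partial Q$, and let $Y:=\psi'(x)-\psi(x)\in[0,1]$. Since
$d\ge2^k\ell$ on $\partial Q$, we have $v(x)\le\bbE Y\le v_k$.

Let $\nu$ be the exit distribution from $Q_s(x)$ of the walk started at $x$.
The function $\omega:=G_Q\nu=G_Q(x,\cdot)-G_{Q_s(x)}(x,\cdot)$ lies in
$[0,C]$, vanishes on $\partial Q$, and is harmonic in
$Q\setminus\partial Q_s(x)$. Harnack's inequality on $\partial Q_s(x)$ and the
maximum principle give $\psi'-\psi\ge cY\omega$ in $Q$. With $u$ computed in
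the domain $Q$, define
\[
p(\lambda):=\langle\nu,u_{\psi+\lambda\omega}\rangle
=\partial_\lambda F_Q(\psi+\lambda\omega).
\]
By subharmonicity, the Gibbs property and the monotonicity of $u$,
\begin{equation}\label{e:step}
v(x)\le\langle\nu,v\rangle=\bbE Y-\bbE\langle\nu,u_\psi-u_{\psi'}\rangle
\le v_k-\bbE\big[p(0)-p(cY)\big].
\end{equation}

The function $p$ is non-negative, non-increasing and convex, and
$\int_0^\infty p\le|F_Q(\psi)|$. Thus $p\le p(0)/2$ at the point
$2|F_Q(\psi)|/p(0)$, and convexity gives
\begin{equation}\label{e:drop}
p(0)-p(\lambda)\ge\min\Big\{\frac{p(0)}2,\;
\frac{\lambda\,p(0)^2}{4|F_Q(\psi)|}\Big\},\qquad\lambda\ge0.
\end{equation}
For $K\ge1$ consider the event
\[
\mathcal G:=\Big\{\max_{Q_s(x)}\psi\le m(s)+K,\ \ |F_Q(\psi)|\le K^2\Big\}.
\]
Lemma~\ref{l:mean} gives $\bbE\psi\le m(s)+C$. By Lemmas~\ref{l:basic}(d)
and~\ref{l:free}(a), $\max_{Q_s(x)}|\psi-\bbE\psi|$ has a uniform Gaussian
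tail. Together with Lemma~\ref{l:cost} this shows that
$\bbP(\mathcal G^c)\le Ce^{-cK^2}$. Choose $K^2:=C_0\log(2/v(x))$, with the
constant $C_0$ so large that $\bbP(\mathcal G^c)\le v(x)/2$. Since $Y\le1$, we
then have $\bbE[Y;\mathcal G]\ge v(x)/2$.

Apply Lemma~\ref{l:free}(c) with $\delta:=1/(12C_0)$, which is allowed for
large $k$. On $\mathcal G$ we get $p(0)\ge ce^{-\delta K^2}$, and so by
\eqref{e:drop},
\[
p(0)-p(cY)\ge cYe^{-3\delta K^2}\ge cY\,v(x)^{1/4}.
\]
Off $\mathcal G$ the left side is non-negative. Now \eqref{e:step} gives
$v(x)+c\,v(x)^{5/4}\le v_k$, which is \eqref{e:rec}.
\end{proof}

\subsection{Proof of Lemma~\ref{l:mean}}

\emph{Lower bound.} This is an analogue of the Keller--Osserman bound for the
equation $\Delta u=e^u$. Let $H(r):=\bbE_{Q_r,0}h(0)$. By the Gibbs property
and monotonicity, $H$ is non-decreasing and $\bbE_{D,b}h(x)\ge H(d(x))$. So it
suffices to bound $m-H$ from above.

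Let $\zeta>0$ be small, $r$ a large integer and $s:=\lfloor\zeta r\rfloor$.
Under $\mu_{Q_{r+2s},0}$, let $\psi$ be the harmonic extension of $h$ from
$\partial Q_{2s}$. For $y\in\partial Q_{2s}$ we have
$Q_r(y)\subset Q_{r+2s}\subset Q_{r+4s}(y)$. Hence
$H(r)\le\bbE\psi\le H(r+4s)$ in $Q_{2s}$. By Lemmas~\ref{l:basic}(d)
and~\ref{l:free}(a), $\max_{Q_s}|\psi-\bbE\psi|\le C_\zeta$ with probability
at least $1/2$. If $H(r+4s)\le m(s)-C_\zeta$, then Lemma~\ref{l:free}(c) with
$\delta=1$ and $K=0$ gives
\[
H(r+4s)\ge H(r+2s)=\bbE\psi(0)+\bbE u_\psi(0)\ge H(r)+c_0,
\]
where $c_0>0$ does not depend on $\zeta$. Fix $\zeta\le c_0/(4\gamma)$, so that
$m(r+4s)-m(r)\le c_0$. In either case,
\[
(m-H)(r+4s)\le\max\{(m-H)(r),\,C\}.
\]
By iteration $m-H$ is bounded above along a geometrically growing sequence,
and by monotonicity of $H$ it is bounded above everywhere.

\medskip\noindent
\emph{Upper bound.} We may take $b=m(\ell)$. Let $w:=m(\ell+d)+K$ on $\bbZ^2$,
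with $K$ a constant to be chosen. We first raise the mean above $w$ by an
external field. The function
$j\mapsto\log\bbE_{D,b}e^{\langle j,h-w\rangle}$ tends to infinity at infinity
in $[0,\infty)^D$, so it has a minimizer $j$ there. Let $\mu_j$ be $\mu_{D,b}$
tilted by $e^{\langle j,h\rangle}$, and let $\bar h$ be its mean, extended by
$b$ off $D$. Minimality gives $\bar h\ge w$ in $D$, with equality where $j>0$.
By FKG, $\bar h\ge\bbE_{D,b}h$. The measure $\mu_j$ is the law of $h^D+\psi$
conditioned to be non-negative, where $\psi:=b+G_Dj$. Hence $L\bar h=j+\rho$
in $D$, with $\rho:=\rho_\psi$.

Let $\Lambda:=\max_D(\bar h-w)$ be attained at $x$. It suffices to bound
$\Lambda$. Put $r:=\ell+d(x)$ and, for a large constant $M$,
\[
U:=\{y\in D\cap Q_{Mr}(x):\ell+d(y)>r/M\}.
\]
On $U$ we have $\bar h\ge m(Mr)+K-2\gamma\log M$. Let $S:=U\cap Q_s(x)$ with
$s=2^{-k}Mr\ge1$. By concavity, $F_D(\psi-1_S)\le F_D(\psi)-\rho(S)$. Using
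Lemmas~\ref{l:basic}(d) and~\ref{l:free}(b), for $K$ large given $M$,
\[
1-e^{-\rho(S)}\le\mu_j\big(\min_Sh<1\big)
\le\int\big(2-\min_Sh\big)_+d\mu_j\le C_Me^{-cK}2^{-ck}.
\]
We have $G_{Q_{Mr}(x)}(x,\cdot)\le C(k+1)$ outside $Q_{s/2}(x)$, and
everywhere if $s<2$. Summing over $k$, we can fix $K=K(M)$ so that
\[
\sum_{y\in U}G_{Q_{Mr}(x)}(x,y)\rho(y)\le1.
\]

Run a simple random walk from $x$ until it leaves $U\setminus\{j>0\}$, and let
$y$ be its final position. By the last display,
$w(x)+\Lambda=\bar h(x)\le\mathsf E\,\bar h(y)+1$. In all cases
$w(y)\le w(x)+\gamma\log(M+2)$. Suppose that $\Lambda\ge2\gamma\log(M+2)$.
Then
\[
\bar h(y)\le w(x)+\Lambda-\tfrac58\gamma\log M
\]
if $y\notin D$ or $j(y)>0$, because there $\bar h(y)\le w(y)$. The same
inequality holds if $\ell+d(y)\le r/M$, because there
$w(y)\le w(x)-\frac58\gamma\log M$. In the remaining case the walk has left
$Q_{Mr}(x)$ without leaving $D$. This has probability at most $CM^{-1/2}$, and
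then $\bar h(y)\le w(x)+\Lambda+\gamma\log(M+2)$. Altogether,
\[
0\le1-\tfrac58\gamma\log M+CM^{-1/2}\log M,
\]
which is false for large $M$. So $\Lambda<2\gamma\log(M+2)$. \qed

\subsection{Proof of Lemma~\ref{l:cost}}

Let $\mu'$ be defined like $\mu_{D,b}$, but with the wall only on
$D\setminus Q$. Off $Q$, the measure $\mu_{D,b}$ has density
$e^{F_Q(\psi)}/\mu'(\min_Qh\ge0)$ with respect to $\mu'$. So the expectation in
the lemma equals $1/\mu'(\min_Qh\ge0)$. To bound it we may assume, by
monotonicity, that $x=0$, $D=Q_{8s}$ and $b=0$.

The mean of $\mu'$ is at most $m(s)+C$, by monotonicity and
Lemma~\ref{l:mean}. It is at least $m(s)-C$ at each $y\in\partial Q_{5s}$, by
the same lemma applied in $Q_s(y)$. Being superharmonic, it is $m(s)+O(1)$
throughout $Q_{5s}$. Lemmas~\ref{l:basic}(d) and~\ref{l:free}(b) now give a
constant $C_1$ with $\mu'(\min_Qh\ge-C_1)\ge3/4$.

Take $f\ge0$ supported in $Q_{3s}$ and equal to $C_1$ on $Q$, with
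$|Lf|\le Cs^{-2}$ and $\langle f,Lf\rangle\le C$. As $Lf$ sums to zero,
$\langle Lf,h\rangle$ has bounded mean under $\mu'$. Its variance is at most
$\langle f,Lf\rangle$ by Lemma~\ref{l:basic}(d). So $\langle Lf,h\rangle\le C$
with probability at least $3/4$. The substitution $h\mapsto h+f$ gives
\[
\mu'\big(\min_Qh\ge0\big)\ge\int_{\{\min_Qh\ge-C_1\}}
e^{-\langle Lf,h\rangle-\frac12\langle f,Lf\rangle}\,d\mu'\ge c,
\]
as required. \qed

\section{Proofs of Theorems~\ref{t:compare} and~\ref{t:strip}}\label{s:compare}

For a constant $t\ge0$ and $S\subset\partial D$, define the \emph{flux}
\[
J_{D,t}(S):=\langle B1_S,\,\bbE_{D,t}h-t\rangle\ge0.
\]
Since $L_D1=B1$, Lemma~\ref{l:basic}(a) gives
\begin{equation}\label{e:flux}
\partial_tF_D(t)=J_{D,t}(\partial D).
\end{equation}
Screening implies that the flux depends little on distant parts of the domain.

\begin{proposition}\label{p:local}
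Let $R\ge2$ be an integer, let $D,D'$ be finite regular sets which agree in
$Q_{8R}(y)$, and let $S\subset\partial D\cap Q_R(y)$. For $t=m(\ell)$,
\begin{equation}\label{e:local}
|J_{D,t}(S)-J_{D',t}(S)|\le C\Big(1+\log_+\frac\ell R\Big)
\Big(R^{-2}\sum_{Q_{5R}(y)}(q_{D,t}+q_{D',t})\Big)^{1/2}.
\end{equation}
\end{proposition}

By \eqref{e:screensum}, the right side is at most $C(1+\log_+(R/\ell))^{-2}$
as long as $\ell/R$ is bounded above.

\begin{proof}[Proof of Theorem~\ref{t:compare}]
Let $\mathbb H_e$ be the set of lattice points strictly to the left of the
directed line $\bbR e$. By Proposition~\ref{p:local}, for finite
$S\subset\partial\mathbb H_e$ the limit
$J_{\mathbb H_e,t}(S):=\lim_{R\to\infty}J_{\mathbb H_e\cap Q_R,t}(S)$ exists
and is invariant under translation of $S$ by $e$. Divide $\partial\mathbb H_e$
into the \emph{cells} $\{z:k\le z\cdot e/|e|^2<k+1\}$, $k\in\bbZ$, and let
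$|e|\,\tau_e(t)$ be the flux through one cell. The function $\tau_e$ is
unchanged by lattice rotations of $e$, and it is bounded by
Lemma~\ref{l:mean}. It is bounded away from zero for $t\le1$, since
Lemma~\ref{l:basic}(b) gives
$u_t(x)\ge\bbE[h^D(x)\mid h^D(x)\ge-t]\ge c$ in any domain.

Fix $\delta>0$ small in terms of $P$ and $\tilde P$, and let
$\epsilon_0:=\delta/2$. The $i$-th side of $P_N$ consists of $a_i(P_N)/|e_i|$
cells. Discard the first and the last $\lceil\delta N/|e_i|\rceil$ of them.
Group the others into a bounded number of pieces, so short that
Proposition~\ref{p:local}, with $R\asymp N$, compares the flux through each
piece in $P^\epsilon_N$ with that in a translate of $\mathbb H_{e_i}$. The
rest of the boundary consists of one piece near each vertex. Do the same for
$\tilde P_N^\epsilon$. Corresponding vertex pieces are lattice translates of
each other, and so are the two domains within distance $100\delta N$ of them.
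Hence Proposition~\ref{p:local} compares their fluxes as well. By
\eqref{e:flux}, for $t=m(\ell)$ and $1\le\ell\le N$,
\begin{equation}\label{e:der}
\Big|\partial_tF_{P_N^\epsilon}(t)-\partial_tF_{\tilde P_N^\epsilon}(t)
-\sum_i\tau_{e_i}(t)\big(a_i(P_N)-a_i(\tilde P_N)\big)\Big|
\le\frac{C}{(1+\log(N/\ell))^{2}},
\end{equation}
uniformly in $\epsilon\le\epsilon_0$. Set
$\kappa_\ell(e):=\int_{m(\ell)}^\infty\tau_e$. Once this is known to be
finite, \eqref{e:compare} follows by integrating \eqref{e:der}, because
$dt\le\gamma\,d\log\ell$.

It remains to study $\kappa_\ell(e)$. Let
$I(\ell):=\ell\int_{m(\ell)}^{m(2\ell)}\tau_e$. Let $T$ be a lattice square
with side $e$, and apply \eqref{e:der} to $2NT$ and $NT$, with $\epsilon=0$,
$N=\lfloor\lambda\ell\rfloor$ and $\lambda\ge3$. After integration,
\[
\Big|4|e|\frac N\ell\,I(\ell)-\big[F_{2NT}-F_{NT}\big]_{m(\ell)}^{m(2\ell)}\Big|\le C,
\]
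with $C$ independent of $\lambda$. For fixed $\lambda$ the bracket has a finite
limit as $\ell\to\infty$, by Lemma~\ref{l:conv}. Hence $I$ is bounded and
$\limsup I-\liminf I\le C/\lambda$. So $I$ converges. Therefore
$\ell\kappa_\ell(e)=\sum_{k\ge0}2^{-k}I(2^k\ell)$ is finite and converges too.
\end{proof}

\subsection{Proof of Proposition~\ref{p:local}}

Assume that $y=0$ and $S\neq\emptyset$, so that $d(0)\le R$. Write
$\lambda:=1+\log_+(\ell/R)$. Let $h^+\sim\mu_{D,t}$. Let $h^-$ be the
conditioned field in $D\cap Q_{7R}$, with boundary value $0$ at points of $D$
and $t$ at the other boundary points. Couple them so that $h^-\le h^+$. The
law of $h^-$ is the same for $D$ and $D'$. So it suffices to bound
$\bbE\langle B1_S,h^+-h^-\rangle$ by the right side of \eqref{e:local}.

\emph{Choice of a cut.} For $x\in D$ with $|x|_\infty\le5R$,
Lemma~\ref{l:mean} gives
\[
\bbE(h^+-h^-)(x)\le m(\ell+6R)-m(d(x)\wedge R)+C
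\le C\lambda+C\log_+(R/d(x)).
\]
By (R2), the sum over these $x$ is at most $C\lambda R^2$. So there is an
integer $R'\in[4R,5R]$ such that, with $U:=D\cap Q_{R'}$ and
$\Sigma:=D\cap\partial U$, the variable
\[
\Xi:=R^{-1}\sum_{z\in\Sigma}(h^+-h^-)(z)\ge0
\]
has mean at most $C\lambda$. By Lemma~\ref{l:basic}(d), applied to $h^+$ and
$h^-$ separately, and by \eqref{e:green}, its variance is at most
$4R^{-2}\sum_{z,z'\in\Sigma}G_D(z,z')\le C$. Thus $\bbE\,\Xi^2\le C\lambda^2$.

\emph{Influence of the cut.} For $\xi\in\bbR^\Sigma$ let $\Phi(\xi)$ be the
mean of $\langle B1_S,h\rangle$ for the conditioned field in $U$, with
boundary values $\xi$ on $\Sigma$ and $t$ elsewhere. By the Gibbs property,
$\bbE\langle B1_S,h^\pm\rangle=\bbE\Phi(h^\pm|_\Sigma)$. By
Lemma~\ref{l:basic}(b), $\Phi$ is convex. Let $\Gamma$ be the covariance of
this field for $\xi=h^+|_\Sigma$, and let $v:=\Gamma B1_S$, extended by zero
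off $U$. Since $\Gamma$ is symmetric,
\[
\partial_z\Phi(h^+|_\Sigma)=\tfrac14\sum_{x\sim z}v(x),\qquad z\in\Sigma.
\]
By \eqref{e:resp}, $0\le v\le1$ and $v$ is subharmonic on
$\bbZ^2\setminus Q_{R+1}$. Put $\bar v:=R^{-2}\sum_Uv\le C$. The mean value
inequality gives $v\le C\bar v$ on $\{|x|_\infty=3R\}$. A walk started next to
$\partial Q_{R'}$ reaches that set before leaving $Q_{R'}$ with probability at
most $C/R$. Hence $\partial_z\Phi(h^+|_\Sigma)\le C\bar v/R$. By convexity,
$h^+\ge h^-$ and the Cauchy--Schwarz inequality,
\[
\bbE\langle B1_S,h^+-h^-\rangle\le C\,\bbE[\bar v\,\Xi]
\le C\lambda\,(\bbE\bar v)^{1/2}.
\]

Finally, $v(x)$ is the covariance of $h^+(x)$ and $\langle B1_S,h^+\rangle$
given $h^+$ off $U$. The conditional means of these two variables are
increasing functions of the field, so by FKG they are positively correlated.
The law of total covariance gives
$\bbE v(x)\le\operatorname{Cov}(h^+(x),\langle B1_S,h^+\rangle)\le q_{D,t}(x)$.
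This proves \eqref{e:local}. \qed

\subsection{Proof of Theorem~\ref{t:strip}}

Write $f(n):=F_{\Pi_{a,n}}(0)$. By FKG, the field is non-negative on a given
cross-section with probability at least $2^{-a}$. Conditioning on the
cross-section and using monotonicity, $f(n+n')\ge f(n)+f(n')-a\log2$. So
$f_a:=\lim_nf(n)/n$ exists. We claim that there are absolute constants $K_0,C$
such that
\begin{equation}\label{e:three}
|f(4n)-3f(2n)+2f(n)|\le C\qquad\text{whenever }K:=n/a\ge K_0.
\end{equation}

Let $E(t):=F_{\Pi_{a,4n}}(t)-3F_{\Pi_{a,2n}}(t)+2F_{\Pi_{a,n}}(t)$. Cut the
boundary of each rectangle into two end pieces of length
$\lfloor n/100\rfloor$ and a bounded number of middle pieces of length at most
$n/1000$. Use Proposition~\ref{p:local}, with $R\asymp n$, to compare end
pieces with each other and middle pieces with the infinite strip. The flux in
the strip is defined by a limit, as for $\mathbb H_e$. In $E'(t)$ the end
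terms cancel since $1-3+2=0$, and the strip terms cancel since also
$4-6+2=0$. Each rectangle is covered by $CK$ boxes of radius $a$. So
\eqref{e:screensum} and \eqref{e:local} give, for $t=m(\ell)$,
\[
|E'(t)|\le CK^{-1/2}\big(1+\log_+(\ell/a)\big)\big(1+\log_+(a/\ell)\big)^{-2}.
\]
Let $\ell_1:=aK^{C_1}$, with $C_1$ a large constant. By Lemma~\ref{l:free}(b)
and a union bound over the same boxes, the three probabilities appearing in
$E(m(\ell_1))$ are at least $1/2$. Therefore
$|E(0)|\le C+CK^{-1/2}(\log K)^2\le C$, which is \eqref{e:three}.

By \eqref{e:three}, the quotient $(f(2n)-f(n))/n$ changes by at most $C/n$
when $n$ is doubled. It tends to $f_a$, so it is within $C/n$ of $f_a$. Take
$n=Ka$ with a fixed integer $K\ge K_0$. By Corollary~\ref{c:rect},
\[
\lim_{a\to\infty}\big(f(2n)-f(n)+2\kappa n\big)
=-12\log\frac{\eta(2iK)}{\eta(iK)}=\pi K+O(1).
\]
Hence $\limsup_a|a(f_a+2\kappa)-\pi|\le C/K$. Let $K\to\infty$. \qed

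\section{Proof of Theorem~\ref{t:smooth}}\label{s:smooth}

We work in the unit disc $\bbD$. Functions in $C^\infty(\partial\bbD)$ are
identified with their harmonic extensions. Products and compositions are always
formed on $\partial\bbD$ and then extended. Write $\av(f)$ for the mean of $f$
over $\partial\bbD$, $\|f\|$ for its norm in $C^5(\partial\bbD)$, and
$\cD(f,k):=\int_\bbD\nabla f\cdot\nabla k$. The functional
$\cF(\sigma):=\cF(\bbD,\sigma)$ is rotation invariant. It is smooth for the
supremum norm, by differentiation under the expectation, since $z^ne^{-cz}$ is
bounded on $z\ge0$.

Screening shows that the Hessian of $\cF$ is almost diagonal, apart from an
explicit Dirichlet form.

\begin{lemma}\label{l:hess}
For $\sigma,f,k\in C^\infty(\partial\bbD)$ with $\min\sigma\ge2$,
\[
\Big|\cF''(\sigma)[f,k]-\cF''(\sigma)[fk,1]-\frac2\pi\cD(f,k)\Big|
\le C\,\|f\|\,\|k\|\,(\min\sigma)^{-4}.
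\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t:smooth}]
\emph{The disc.} Let $\phi(s):=\cF(s)$ for constant $s$. Rotation invariance
gives $\cF'(s)[f]=\phi'(s)\av(f)$. For the automorphism
$z\mapsto(z-r)/(1-rz)$ of $\bbD$, the logarithm of the modulus of the
derivative at $e^{i\vartheta}$ is
\[
\sigma_r=2r\cos\vartheta+r^2(\cos2\vartheta-1)+O(r^3).
\]
By \eqref{e:cov}, $\cF(s+\sigma_r)=\cF(s)$. The coefficient of $r^2$ in this
identity reads $2\cF''(s)[\cos,\cos]=\phi'(s)$, and by rotation the same holds
for $\sin$. Now $\cos^2+\sin^2=1$ and $\cD(\cos,\cos)=\cD(\sin,\sin)=\pi$. So
Lemma~\ref{l:hess} gives
\[
\phi'(s)=\phi''(s)+4+O(s^{-4}).
\]
Equivalently, $(e^{-s}(\phi'-4))'=O(e^{-s}s^{-4})$. Integrating twice, we find
real constants $c_1',c_2'$ with
\begin{equation}\label{e:disc}
\phi(s)=-c_1'e^s+4s+c_2'+o(1).
\end{equation}

\emph{General boundary data.} Fix $\sigma\in C^\infty(\partial\bbD)$ and put
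\[
I(\lambda):=\int\chi(t-s)\,\cF(t+\lambda\sigma)\,dt,\qquad0\le\lambda\le1.
\]
For fixed $\lambda$ and $0\le\beta\le\lambda$, define
\[
f_{t,\beta}:=\sigma\,\chi\big(t-s-(\lambda-\beta)\sigma\big),\qquad
V(\beta):=\int\cF'(t+\beta\sigma)[f_{t,\beta}]\,dt.
\]
The functions $f_{t,\beta}$ are bounded in norm, vanish unless $|t-s|\le C$,
and satisfy $\partial_\beta f_{t,\beta}=\sigma\,\partial_tf_{t,\beta}$ and
$\int f_{t,\beta}\,dt=\sigma$. Differentiate $V$, integrate by parts in $t$,
and apply Lemma~\ref{l:hess}:
\begin{align*}
V'(\beta)&=\int\Big(\cF''(t+\beta\sigma)[f_{t,\beta},\sigma]
-\cF''(t+\beta\sigma)[f_{t,\beta}\,\sigma,1]\Big)dt\\
&=\frac2\pi\cD(\sigma,\sigma)+O(s^{-4}).
\end{align*}
At the endpoints, $V(\lambda)=I'(\lambda)$ and, after a change of variable,
\[
V(0)=\int\phi'(t)\av(f_{t,0})\,dt
=\partial_\lambda\int\chi(t-s)\av\big(\phi(t+\lambda\sigma)\big)\,dt.
\]
Integrating over $\beta$ and then over $\lambda$, we obtain
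\begin{equation}\label{e:transport}
I(1)=\int\chi(t-s)\av\big(\phi(t+\sigma)\big)\,dt
+\frac1\pi\cD(\sigma,\sigma)+O(s^{-4}).
\end{equation}

\emph{Conclusion.} Let $f:\bbD\to W$ be conformal. As $\partial W$ is smooth,
$\sigma:=\log|f'|$ is smooth on $\overline\bbD$. By \eqref{e:cov}, $I(1)$ is
the left side in the theorem. By \eqref{e:disc} and \eqref{e:transport}, it
equals
\[
-c_1''\av(e^\sigma)\,e^s+4s+4\av(\sigma)+\frac1\pi\cD(\sigma,\sigma)+c_2''+o(1),
\]
where $c_1'',c_2''$ depend only on $\chi$. Here
$2\pi\av(e^\sigma)=|\partial W|$. The Polyakov--Alvarez formula \cite{Alv,OPS}
states that
\[
\log\det\Delta_W=\log\det\Delta_\bbD-\frac1{12\pi}\cD(\sigma,\sigma)
-\frac13\av(\sigma),
\]
and the theorem follows.
\end{proof}

\subsection{Proof of Lemma~\ref{l:hess}}

Let $D:=N\bbD\cap\bbZ^2$ and $T(b):=F_D(\hat b)$. For a symmetric matrix $M$
on $D$ and functions $f,k$ on $\partial D$, put
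$K_M(z,z'):=\langle B\delta_z,MB\delta_{z'}\rangle$ and
\[
\cE_M(f,k):=\tfrac12\sum_{z,z'\in\partial D}
K_M(z,z')\big(f(z)-f(z')\big)\big(k(z)-k(z')\big).
\]
Write $\Gamma:=\Gamma_{\hat b}$. By Lemma~\ref{l:basic}(a),
$T''(b)[f,k]=\langle Bf,(\Gamma-G_D)Bk\rangle$. Hence
\begin{equation}\label{e:hess}
T''(b)[f,k]-T''(b)[fk,1]=\cE_{G_D}(f,k)-\cE_\Gamma(f,k).
\end{equation}

\emph{The term $\cE_\Gamma$.} By FKG, $K_\Gamma\ge0$. Fix $z\in\partial D$,
and let $v:=\Gamma B\delta_z$ and $w(x):=|x-z|^2$. Since $Lw=-1$, we have
$Bw=L_Dw+1$ in $D$. By \eqref{e:resp},
\[
\sum_{z'}K_\Gamma(z,z')|z-z'|^2=\langle v,Bw\rangle
=\langle L_Dv,w\rangle+\sum_Dv\le1+\sum_Dv.
\]
Sum over $z$ and use \eqref{e:screensum}. For $0\le b\le m(\ell)$ and
$\ell\le N$, this gives
\begin{equation}\label{e:second}
N^{-2}\sum_{z,z'}K_\Gamma(z,z')|z-z'|^2\le C/N+C\big(1+\log(N/\ell)\big)^{-4}.
\end{equation}

\emph{The term $\cE_{G_D}$.} Given $f\in C^\infty(\partial\bbD)$, continue its
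harmonic extension to a function on $\bbR^2$ with $C^3$ norm at most $C\|f\|$.
Let $f_N$ be the restriction of $f(\cdot/N)$ to $\partial D$. In $D$ we have
$L(f(\cdot/N))=O(N^{-3})$. So $\hat f_N-f(\cdot/N)$ is uniformly $O(1/N)$, and
its Dirichlet energy is $O(N^{-2})$. Summation by parts gives
\begin{equation}\label{e:dir}
\cE_{G_D}(f_N,k_N)=\tfrac14\sum_{\text{edges meeting }D}
\nabla\hat f_N\,\nabla\hat k_N\longrightarrow\tfrac14\cD(f,k).
\end{equation}

\emph{Passage to the limit.} For $y$ in a small ball around $0\in\bbR^4$, let
\[
T_N(y):=T\big(m(N)-\gamma(\sigma_N+y_1f_N+y_2k_N+y_3f_Nk_N+y_4)\big).
\]
Since $f_Nk_N=(fk)_N+O(1/N)$, Lemma~\ref{l:conv} shows that $T_N(y)$ converges
to $\cF(\sigma+y_1f+y_2k+y_3fk+y_4)$. By concavity the convergence is locally
uniform. For large $N$ the boundary data lie in $[0,m(\ell)]$, with
$\ell:=Ne^{1-\min\sigma}$. By \eqref{e:hess}--\eqref{e:dir} and
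$\gamma^2/4=2/\pi$, uniformly in the ball,
\[
\Big|(\partial_1\partial_2-\partial_3\partial_4)T_N-\frac2\pi\cD(f,k)\Big|
\le C\,\|f\|\,\|k\|\,(\min\sigma)^{-4}+o(1).
\]
This inequality passes to the limit in the sense of distributions. The limit
function is smooth, so the inequality holds for it at $y=0$. \qed

\section{Proofs of auxiliary lemmas}\label{s:aux}

\begin{proof}[Proof of Lemma~\ref{l:basic}]
Up to a constant,
$F_D(\psi)=\log\int_{h\ge0}e^{-\frac12\langle h-\psi,L_D(h-\psi)\rangle}dh$.
Part (a) follows by differentiation and Pr\'ekopa's theorem. Part (d) is
Harg\'e's inequality \cite{Har}, which holds for any probability measure with
a log-concave density with respect to a Gaussian measure. The FKG inequality
holds because the density satisfies the lattice condition.

For the other claims we use the heat bath dynamics. Let $\bar\Phi$ be the tail
of the standard normal law, and let
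\[
M(w):=\bar\Phi(w)/|\bar\Phi'(w)|=\int_0^\infty e^{-wx-x^2/2}dx
\]
be the Mills ratio. It is decreasing and convex. For $U\in(0,1)$ define
$z=z_U(w)\ge w$ by $\bar\Phi(z)=U\bar\Phi(w)$. If $U$ is uniform, then $z_U(w)$
is a standard normal variable conditioned to exceed $w$. Differentiating in $w$,
\[
z'=\frac{M(z)}{M(w)}\in(0,1],\qquad(\log z')'=\frac{M'(z)-M'(w)}{M(w)}\ge0.
\]
For $h^D$ conditioned on $h^D+\psi\ge0$, an update at $x$ replaces the value at
$x$ by $a+z_U(-\psi(x)-a)$, where $a$ is the average over the neighbors. This
expression is non-decreasing in $a$, non-increasing in $\psi(x)$, and jointly
convex.

Let $\psi$ be finite. Start from the configuration $-\psi$ and sweep $D$
repeatedly, using the same uniform variables for all $\psi$. By induction,
every coordinate at every time is a convex non-increasing function of $\psi$.
The chain converges in law to the conditioned field, since a sweep has a
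positive transition density. It lies between $-\psi$ and a stationary copy, so
the means converge as well. This proves (b), with infinite values of $\psi$
handled by a limit.

For $\mu_{D,b}$ the update is $a+z_U(-a)$, where $a$ now includes the boundary
values. At a site without a wall it is $a+z_U(-\infty)$. This gives the
stochastic monotonicity in (c), and the coupling $h\le h'$. In the same
coupling $h'-1\le h$, by the monotonicity in $\psi$ just proved. Lastly,
$\rho_{\hat b}(x)=\bbE_{D,b}[h(x)-a]=\bbE\,z_U(-a)$ is the mean of a
non-increasing function of the field. So it is non-increasing in $b$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:free}]
(a) By \eqref{e:green}, $\operatorname{Var}\varphi\le g\log(r/s)+C$ on
$Q_s(y)$. The expected oscillation of $\varphi$ on $Q_s(y)$ is bounded
\cite[Lemmas 2.4 and 2.5]{FLW}. Apply the Borell--TIS inequality.

(b) By Jensen's inequality we may replace $D$ by $D\cup Q_{2s}(y)$. On
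$Q_s(y)$ the field is then $h^{Q_{2s}(y)}+\varphi$. With
$K':=K+\frac58\gamma\log(r/s)$ we have $m(r)+K\ge m(s)+K'$. So the expectation
is at most
\[
\bbE\big(\max h^{Q_{2s}}-m(s)-K'/2\big)_+
+\bbE\big(\max_{Q_s(y)}\varphi-K'/2\big)_+ .
\]
Both terms are at most $Ce^{-cK'}$. For the first use \eqref{e:max}. For the
second use (a) and $\log(2r/s)\le C(1+K')$.

(c) By Lemma~\ref{l:basic}(b) we may take $\psi=m(s)+K$ on $Q_s$ and
$\psi=\infty$ elsewhere. Let
$\Psi(K):=\log\bbP(\max_{Q_s}h^{Q_{2s}}\le m(s)+K)$, a concave function. Since
$G_{Q_{2s}}\ge c$ between points of $Q_s\cup\partial Q_s$, on this set
\[
u_\psi=G_{Q_{2s}}\rho_\psi\ge c\,\rho_\psi(Q_s)=c\,\Psi'(K).
\]
Write $h^{Q_{2s}}=h^{Q_{\zeta s}}+\varphi$ with independent summands. Choose
$\zeta=\zeta(\delta)$ so small that $\operatorname{Var}\varphi\ge4/\delta$ on
$Q_{\zeta s}$ for all large $s$. Evaluating $\varphi$ at the maximizer of
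$h^{Q_{\zeta s}}$ and using \eqref{e:max},
\[
-\Psi(K)\ge\bbP\big(\max_{Q_s}h^{Q_{2s}}>m(s)+K\big)
\ge\tfrac12\bar\Phi\big(\tfrac12\sqrt\delta\,(K+C_\delta)\big)
\ge c_\delta e^{-\delta K^2/2}.
\]
By (b), $-\Psi(K+K')\le Ce^{-cK'}$ for large $K'$. For $K':=C_\delta(1+K^2)$
this is at most half of the last lower bound. Concavity now gives
$\Psi'(K)\ge(\Psi(K+K')-\Psi(K))/K'\ge c_\delta e^{-\delta K^2}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:conv}]
By symmetry we may consider the event $\{h\le m(N)-\gamma\sigma_N\}$. The sets
$D_N':=\{x\in D_N:\dist_\infty(x/N,W^c)>1/N\}$ are admissible approximations
of $W$ in the sense of \cite{BL18,BL20}. By \cite[Corollary 2.2]{BL18}, the
point process of the pairs $(x/N,h^{D'_N}(x)-m(N))$ converges to a cluster
process. Each cluster has a single position, and the highest points of the
clusters form the Poisson process of intensity $Z^W\otimes e^{-\alpha y}dy$.

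The upper bounds in \eqref{e:max} and \eqref{e:small} hold, with a factor $2$,
for the DGFF on any subset of the box \cite[Lemma 2.1]{FLW}. So for both $D_N$
and $D_N'$ the centered maximum is tight from above, and the vertices within
$\delta N$ of $N\partial W$ violate the constraint with probability
$O(\sqrt\delta)$. Since $\alpha\gamma=4$, the claim follows for $D_N'$.

Now write $h^{D_N}=h^{D_N'}+\varphi_N$. The rescaled exit distributions of the
random walk from $D_N$ and from $D'_N$ both converge to the harmonic measure
of $W$. So $\operatorname{Var}\varphi_N(x)=G_{D_N}(x,x)-G_{D_N'}(x,x)$ tends
to zero, uniformly for $x/N$ in compact subsets of $W$. As $\varphi_N$ is
harmonic, the mean value inequality shows that the maximum of $|\varphi_N|$
over such sets tends to zero in probability. The claim for $D_N$ follows,
because $\cF(W,\cdot)$ is continuous.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:round}]
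Let $\epsilon_j\to0$. By Lemma~\ref{l:conv} there are $N_1<N_2<\cdots$ such
that $F_{N_jP^{\epsilon_j}}(m(N_j)-\gamma s)$ is within $1/j$ of
$\cF(P^{\epsilon_j},s)$. The sets $N_jP^{\epsilon_j}$ approximate $P$ in the
sense of the same lemma, so these numbers converge to $\cF(P,s)$.

For the determinants, let $\mathsf K_W(t)$ be the trace of the Dirichlet heat
kernel of $W$, and put
\[
E_\epsilon:=\mathsf K_{P^\epsilon}-\mathsf K_P
-\mathsf K_{\tilde P^\epsilon}+\mathsf K_{\tilde P}.
\]
If two domains agree in a disc of fixed radius around $x$, their heat kernels
at $(x,x)$ differ by $O(e^{-c/t})$. This is Kac's principle of not feeling the
boundary, and it follows from the Brownian bridge representation. For $x$
within a small fixed distance of a vertex, compare $P^\epsilon$ with a
translate of $\tilde P^\epsilon$, and $P$ with a translate of $\tilde P$. For
the other $x$, compare $P^\epsilon$ with $P$, and $\tilde P^\epsilon$ with
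$\tilde P$. This gives $|E_\epsilon(t)|\le Ce^{-c/t}$ for $t\le1$, uniformly
in small $\epsilon$. For $t\ge1$ we have $|E_\epsilon(t)|\le Ce^{-ct}$, as all
the domains lie in a fixed disc. For each $t$, the bridge representation also
gives $E_\epsilon(t)\to0$ as $\epsilon\to0$.

The corresponding combination of zeta functions is
$\Gamma(z)^{-1}\int_0^\infty t^{z-1}E_\epsilon(t)\,dt$. Its derivative at
$z=0$ is $\int_0^\infty E_\epsilon(t)\,dt/t$, which tends to zero by dominated
convergence.
\end{proof}

\end{document}
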